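\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{tm}{Theorem}
\newtheorem{proposition}[tm]{Proposition}
\newtheorem{lemma}[tm]{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\Q}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\def\pair#1#2{\langle#1,#2\rangle}

\begin{document}

\title{Heights of points of low degree on modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a modular curve of index $\mu$. We show that the N\'eron--Tate
height of a sum of $d$ points of $X$ is at least $1/12-\varepsilon$ times the
sum of the heights of their $j$-invariants, up to a bounded term. This holds for
$d$ up to $\mu$ divided by a power of the logarithm of the level. The factor is
optimal up to $2+o(1)$, and the range is optimal up to logarithms. Over function
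fields of characteristic $0$ we deduce an explicit height bound for all points
of such degrees, which involves neither a discriminant nor a conductor.
\end{abstract}
\maketitle

\section{Introduction}

To know the torsion groups of elliptic curves over number fields of degree $d$,
one has to know the points of degree $d$ on the modular curves $X_1(m,n)$. Mazur
\cite{maz} settled the case $d=1$, and Merel \cite{mer} proved that for each $d$
only finitely many groups occur; see \cite{yap} for a recent new proof for prime
orders. Najman \cite{naj} found that $\Z/21\Z$ occurs over a cubic field,
although $X_1(21)$ has gonality $4$. Points of degree below the gonality also
enter the classifications in degrees $5$ and $6$ \cite{naj5,naj6}.

The main general tool for such points is a theorem of Abramovich \cite{abr}: the
gonality of a modular curve $X$ is at least a constant times its index $\mu$. So
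two different effective divisors of degree less than $c\mu$ are never linearly
equivalent. This is a qualitative statement. It does not say whether the points
of such a divisor can nearly cancel in the Jacobian, so that their sum has a much
smaller height than they do. The purpose of this paper is to show that they
cannot.

Let $\Gamma\subset\SL_2(\Z)$ be a subgroup of index $\mu$ containing
$\pm\Gamma(N)$, let $X$ be its modular curve, and let $\infty$ be a cusp. We
consider an integer $d\geq1$ and a number $\kappa$ which satisfy one of the
following two conditions.
\begin{itemize}
\item[(A)] $\kappa=1/60$, and $d\leq \mu/(300\ell)$ for some prime $\ell\geq101$
which does not divide $N$.
\item[(B)] $\kappa=1/12-\varepsilon$ with $0<\varepsilon<1/12$, and
$d\leq\mu/(A\log 3N)^A$. Here $A=A(\varepsilon)$ is a constant which is chosen
in Section \ref{sec:proof}.
\end{itemize}
For example, if $X=X_1(p)$ with $p>101$ prime, then (A) allows every
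$d\leq(p^2-1)/60600$.

Our main result is the following.

\begin{tm}
\label{main}
Assume {\rm(A)} or {\rm(B)}. There is a constant $C=C(X,d,\kappa)$ such that
\begin{equation}
\label{mainineq}
\hat h\Big(\sum_{i=1}^d[x_i-\infty]\Big)\geq\kappa\sum_{i=1}^d h(j(x_i))-C
\end{equation}
for all $x_1,\ldots,x_d\in X(\Qbar)$.
\end{tm}

There is no exceptional set. The points may be conjugate, isogenous or equal.

Over a function field the same argument has no error term, and it gives a
completely explicit bound.

\begin{tm}
\label{ff}
Assume {\rm(A)} or {\rm(B)}. Let $k$ be an algebraically closed field of
characteristic $0$, let $K_0$ be the function field of a curve of genus $\gamma$
over $k$, and let $K/K_0$ be an extension of degree at most $d$. Let $x\in X(K)$
be a point with non-constant $j$-invariant, and put $\deg j=[K:k(j(x))]$.
\begin{itemize}
\item[a)] We have
$$\frac{\deg j}{[K:K_0]}\leq\frac{2\gamma-2}{\kappa}.$$
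\item[b)] If $K=K_0(x)$, then the genus $g_K$ of $K$ satisfies
$$\frac{2g_K-2}{[K:K_0]}\leq\frac{2\gamma-2}{6\kappa}.$$
\end{itemize}
\end{tm}

So let $E$ be a non-isotrivial elliptic curve with a point of order $n$ over an
extension $K/K_0$ of degree at most $n^{2-\varepsilon}$, with $n$ large in terms
of $\varepsilon$. Then $\deg j(E)/[K:K_0]$ is at most
$(12+\varepsilon)(2\gamma-2)$, however ramified $K$ is and however many bad
places $E$ has. The classical Szpiro inequality bounds $\deg j(E)$ in terms of
exactly these two quantities.

The problem behind this work is to find the true order of growth in $d$ of
torsion over number fields; see \cite{hs}, and \cite{ds} for conditional results.
We do not solve it. We have no useful estimate for the dependence of $C$ on $X$,
and so Theorem \ref{main} gives no new bound for torsion over number fields.

Both theorems follow from the nefness of an explicit divisor class on $X^d$. We
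prove this modulo a prime, by pairing a sum of maps to $X$ with Frobenius
translates of a part of that sum. The supersingular points force the pairing to
be very negative, and then the sum cannot be small.

Let us mention where the ingredients come from. The use of supersingular points
to bound gonality is due to Ogg \cite{ogg}; see also \cite{poo}. The upper bound
for the pairing of two distinct maps is Mumford's inequality \cite{mum}. Weighted
sums of powers of Frobenius are modelled on the argument of Drinfeld and
Vl\u adu\c t \cite{dv}. Ample cones of symmetric products of general curves were
studied by Kouvidakis \cite{kou} and Pacienza \cite{pac}, and Hwang and To
\cite{ht} obtained related positivity from the injectivity radius. Heights on
$X_0(p)^2$, with constants polynomial in $p$, were studied by Parent \cite{par}.

\section{Conventions and notation}

Curves are smooth, projective and geometrically connected unless we say
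otherwise. We write $g$ for the genus of $X$ and $J$ for its Jacobian. For the
modular curve of the introduction, the map $j$ has degree $\mu$, and the genus
formula gives
\begin{equation}
\label{genus}
2g-2\leq\mu/6-1.
\end{equation}
We take $A\geq3$, so that (A) and (B) both force $\mu>6$ and hence $N\geq3$.

By $h$ we denote the absolute logarithmic Weil height on $\mathbb P^1$. By
$\hat h$ we denote the N\'eron--Tate height on $J$ attached to
$\Theta+[-1]^*\Theta$, where $\Theta$ is a theta divisor.

On $X^d$, let $\xi=\sum_i\operatorname{pr}_i^*(\infty)$, and let $\Delta_{ij}$ be
the divisor $x_i=x_j$. We put
\begin{equation}
\label{defM}
M=(2g-2)\xi-2\sum_{i<j}\Delta_{ij}.
\end{equation}
Numerical equivalence is written $\equiv$.

Let $Y$ and $X$ be any curves over an algebraically closed field. For morphisms
$u,v:Y\rightarrow X$, let $(u\cdot v)$ be the intersection number of their graphs
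in $Y\times X$. It equals $\deg(u,v)^*\mathcal O(\Delta)$, where
$\Delta\subset X\times X$ is the diagonal. We define
$$\pair uv=\deg u+\deg v-(u\cdot v),$$
and extend this bilinearly to the real vector space with basis the set of
morphisms $Y\rightarrow X$. A constant morphism has degree $0$ and pairs to $0$
with everything.

For a morphism $\mathbf u=(u_1,\ldots,u_d):Y\rightarrow X^d$ we always write
$$a=u_1+\cdots+u_d,\qquad H=\deg u_1+\cdots+\deg u_d .$$
Since $(u\cdot u)=(2-2g)\deg u$, we have
\begin{equation}
\label{degM}
\deg\mathbf u^*\xi=H,\qquad
\deg\mathbf u^*M=-\sum_{i,j}(u_i\cdot u_j)=\pair aa-2dH .
\end{equation}

\section{Curves with many points over a finite field}

In this section $X$ is any curve over $\F_q$, where $q=\ell^2$, and $F$ is its
$q$-th power Frobenius morphism. The curve $Y$ and all morphisms are defined over
$\overline\F_q$. We write $Fu$ for $F\circ u$, so that $\deg Fu=q\deg u$.

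\begin{lemma}
\label{form}
The form $\pair{\ }{\ }$ is positive semi-definite. For morphisms $u$ and $v$ we
have:
\begin{itemize}
\item[a)] $\pair uv\leq\deg u+\deg v$ if $u\neq v$;
\item[b)] $\pair uu=2\deg u+(2g-2)\deg u$;
\item[c)] $\pair u{Fu}=\deg u+\deg Fu-\#X(\F_q)\deg u$;
\item[d)] $\pair{Fu}{Fv}=q\pair uv$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Gamma_u$ be the graph of $u$. The divisor
$$\Gamma_u^0=\Gamma_u-(\deg u)(\mathrm{pt}\times X)-(Y\times\mathrm{pt})$$
is orthogonal to the fibres of both projections, and
$\pair uv=-\Gamma_u^0\cdot\Gamma_v^0$. So the first claim is the Hodge index
theorem.

Distinct graphs have non-negative intersection number, which is a). Part b)
follows from $\Delta^2=2-2g$. The pull-back of $\Delta$ by
$(\mathrm{id},F):X\rightarrow X\times X$ is the reduced divisor $X(\F_q)$, which
gives c). Finally $(F\times F)^*\Delta=q\Delta$, which gives d).
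\end{proof}

Part c) suggests that $\pair a{Fa}$ is very negative when $X$ has many rational
points. This can fail, because a coincidence $u_i=Fu_j$ contributes a larger
positive term by b). The proof of the next proposition discards the maps for
which this happens too often, and shows that they carry little of the total
degree.

\begin{proposition}
\label{key}
Let $G>0$ be a real number such that
$$g-1\leq G\quad\text{and}\quad\#X(\F_q)\geq(\ell-1)G.$$
Let $n\geq1$ be an integer and let $\rho>0$. Put
$$\beta=\frac1{\rho(\ell-1)},\qquad
e=2\rho+\frac1\ell+\frac{2\ell^nd}{(1-\beta)G},$$
and suppose that $\beta<1$ and $ne<1$. Then every morphism
$\mathbf u:Y\rightarrow X^d$ satisfies
$$\pair aa\geq\frac{(1-\beta)(1-ne)^2}{1+1/n+n^2e}\,GH .$$
\end{proposition}

\begin{proof}
We may assume that $H>0$, and we may delete the constant morphisms from $a$. For
a non-constant morphism $u$, let $m(u)$ be the number of $i$ with $u_i=u$. Then
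$$a=\sum_u m(u)u,\qquad \sum_u m(u)\leq d,\qquad \sum_u m(u)\deg u=H.$$
Call $u$ \emph{good} if $m(u)>0$ and
\begin{equation}
\label{good}
m(F^ku)\leq\rho\,\ell^{-k}m(u)\quad\text{for all }k\geq1.
\end{equation}
Put
$$b=\sum_{u\text{ good}}m(u)u,\qquad W=\sum_{u\text{ good}}m(u)^2\deg u .$$

We first bound $W$ from below. Suppose that $m(u)>0$ and that $u$ is not good.
Then $m(u)<\rho^{-1}\ell^km(F^ku)$ for some $k\geq1$. As
$\deg u=\ell^{-2k}\deg F^ku$, it follows that
$$m(u)\deg u\leq\rho^{-1}\sum_{k\geq1}\ell^{-k}\,m(F^ku)\deg F^ku .$$
For each $k$ the map $u\mapsto F^ku$ is injective. So the sum of the right-hand
side over all $u$ is at most $\rho^{-1}\sum_{k\geq1}\ell^{-k}H=\beta H$. Since
$m(u)^2\geq m(u)$, we obtain
\begin{equation}
\label{WH}
W\geq(1-\beta)H>0 .
\end{equation}

Next let $a'=\sum_v m'(v)v$ be either $a$ or $b$. In both cases
$0\leq m'\leq m$, and $m'(u)=m(u)$ for good $u$. Let $1\leq k\leq n$, and put
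$\delta_k=1$ if $k=1$ and $\delta_k=0$ otherwise. We expand
$$\pair{a'}{F^kb}=\sum_v\sum_{u\text{ good}}m'(v)m(u)\pair v{F^ku}$$
and apply Lemma \ref{form}. We use b) for the terms with $v=F^ku$, we use c) for
the terms with $v=u$ when $k=1$, and we use a) for all other terms. The first two
cases do not overlap, as $\deg Fu\neq\deg u$. This gives
$$\pair{a'}{F^kb}\leq(1+q^k)dH
+2Gq^k\sum_{u\text{ good}}m(F^ku)m(u)\deg u-\delta_k(\ell-1)GW .$$
By \eqref{good}, the middle term is at most $2\rho\ell^kGW$. We divide by
$\ell^k$, and use \eqref{WH} together with $\ell^{-k}+\ell^k\leq2\ell^n$. The
result is
\begin{equation}
\label{cross}
\ell^{-k}\pair{a'}{F^kb}\leq(e-\delta_k)GW\qquad(1\leq k\leq n).
\end{equation}
In the same way, a) and b) give
\begin{equation}
\label{bb}
\pair bb\leq2dH+2GW\leq(2+e)GW .
\end{equation}

Now put $c_k=(n+1-k)/n$ for $1\leq k\leq n+1$, and
$$z=\sum_{k=1}^nc_k\ell^{-k}F^kb .$$
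The $c_k$ are non-negative, $c_1=1$, $c_{n+1}=0$ and $\sum c_k\leq n$. So
\eqref{cross} with $a'=a$ gives
$$\pair az\leq-(1-ne)GW<0 .$$
By Lemma \ref{form} d), \eqref{bb} and \eqref{cross} with $a'=b$,
\begin{align*}
\pair zz&=\sum_{k,k'=1}^nc_kc_{k'}\,\ell^{-|k-k'|}\pair b{F^{|k-k'|}b}\\
&\leq\Big(2\sum_{k=1}^nc_k^2-2\sum_{k=1}^nc_kc_{k+1}+n^2e\Big)GW\\
&=\Big(c_1^2+\sum_{k=1}^n(c_k-c_{k+1})^2+n^2e\Big)GW
=\Big(1+\frac1n+n^2e\Big)GW .
\end{align*}
The Cauchy--Schwarz inequality $\pair az^2\leq\pair aa\pair zz$ now gives
$$\pair aa\geq\frac{(1-ne)^2}{1+1/n+n^2e}\,GW,$$
and \eqref{WH} finishes the proof.
\end{proof}

\section{Auxiliary results}

We return to the modular curve $X$ of $\Gamma$. It has a smooth projective model
over $\Z[\zeta_N,1/N]$, on which the cusp $\infty$ is a section. The geometric
fibres of this model are the quotients by $\Gamma$ of the fibres of $X(N)$; see
\cite{dr,km}. The following lemma is well known (compare \cite{poo}), and we
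recall its proof.

\begin{lemma}
\label{ss}
Let $\ell\nmid N$ be a prime. A geometric fibre of $X$ in characteristic $\ell$
has a model over $\F_{\ell^2}$ with at least $(\ell-1)\mu/12$ rational points.
\end{lemma}

\begin{proof}
Let $V=(\Z/N\Z)^2$, with the Frobenius of $\F_{\ell^2}$ acting as multiplication
by $-\ell$. The pairing $(v,w)\mapsto\zeta_N^{\det(v,w)}$ is Galois equivariant.
The moduli space of elliptic curves $E$ with a symplectic isomorphism
$V\simeq E[N]$ gives a model of $X(N)$ over $\F_{\ell^2}$. The action of
$\SL_2(\Z/N\Z)$ on it is defined over $\F_{\ell^2}$, and we take the quotient by
$\Gamma$.

Every supersingular elliptic curve has a model over $\F_{\ell^2}$ whose Frobenius
endomorphism is $-\ell$. So all the supersingular points are rational. Above a
supersingular curve $E$ there are at least $2\mu/\#\Aut E$ points of $X$. The
lemma follows from the mass formula $\sum_E1/\#\Aut E=(\ell-1)/24$.
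\end{proof}

\begin{lemma}
\label{lift}
Let $t$ be a real number and let $\ell\nmid N$ be a prime. If $M-t\xi$ is nef on
a geometric fibre of $X^d$ in characteristic $\ell$, then it is nef on $X^d$ over
every algebraically closed field of characteristic $0$.
\end{lemma}

\begin{proof}
The divisors $\xi$ and $\Delta_{ij}$ extend to Cartier divisors on the smooth
model of $X^d$. Let $Z\subset X^d$ be an irreducible curve over $\Qbar$, possibly
singular. It is defined over a number field containing $\zeta_N$. Its closure
over the local ring of that field at a prime above the given one is flat. So the
degree of $M-t\xi$ on $Z$ equals its degree on an effective $1$-cycle of the
special fibre, and is non-negative. Finally, nefness is unchanged by an extension
of algebraically closed fields, because this holds for ampleness and the nef cone
is the closure of the ample cone.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{ff}}
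\label{sec:proof}

\begin{proposition}
\label{nef}
Assume {\rm(A)} or {\rm(B)}. Then $M-\kappa\mu\xi$ is nef on $X^d$ in
characteristic $0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lift} and \eqref{degM}, it is enough to find a prime $\ell\nmid N$
such that
\begin{equation}
\label{goal}
\pair aa\geq(\kappa\mu+2d)H
\end{equation}
for all curves $Y$ and all morphisms $\mathbf u:Y\rightarrow X^d$ over
$\overline\F_\ell$. By \eqref{genus} and Lemma \ref{ss}, we may use Proposition
\ref{key} with $G=\mu/12$.

Suppose that (A) holds. We take the prime $\ell$ given there, $n=1$ and
$\rho=1/20$. Then $\beta\leq1/5$ and $\ell d/G\leq1/25$, so
$$e\leq\frac1{10}+\frac1{101}+\frac1{10}<0.21 .$$
Hence
$$\pair aa\geq\frac{0.8\cdot0.79^2}{2.21}\cdot\frac{\mu H}{12}\geq0.018\,\mu H .$$
On the other hand $\kappa\mu+2d\leq(1/60+2/30300)\mu<0.017\mu$. This proves
\eqref{goal}.

Suppose now that (B) holds. Choose $n$ with $(1+1/n)^{-1}>1-6\varepsilon$. Then
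choose $0<\eta<\min(\varepsilon,1/n)$ so small that
$$\frac{(1-\eta)(1-n\eta)^2}{1+1/n+n^2\eta}\geq1-6\varepsilon,$$
and put $\rho=\eta/4$. By Chebyshev's estimate for the product of the primes up
to a given bound, there is a prime $\ell\nmid N$ with
$$1+4/\eta^2\leq\ell\leq A_0\log3N,$$
where $A_0$ depends only on $\varepsilon$. We fix
$$A=\max(3,\,n+1,\,A_0,\,192/\eta).$$
Then $(A\log3N)^A\geq192\,\ell^n/\eta$, so (B) gives $d\leq\eta G/(16\ell^n)$. It
follows that $\beta\leq\eta<1/2$ and
$$e\leq\frac\eta2+\frac\eta4+\frac\eta4=\eta .$$
Proposition \ref{key} gives $\pair aa\geq(1/12-\varepsilon/2)\mu H$. Since
$2d\leq\varepsilon\mu/2$, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $s:X^d\rightarrow J$ send $(x_i)$ to $\sum[x_i-\infty]$, and put
$$L=s^*(\Theta+[-1]^*\Theta),\qquad
R=\sum_{i=1}^d(j\circ\operatorname{pr}_i)^*\mathcal O(1).$$
The left-hand side of \eqref{mainineq} is a height function for $L$, and
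$\sum h(j(x_i))$ is a height function for $R$. We have $R\equiv\mu\xi$. The
formula for the class of the diagonal in a symmetric product
\cite[Chapter VIII, \S5]{acgh} says that
$s^*\Theta\equiv(g+d-1)\xi-\sum_{i<j}\Delta_{ij}$. In other words,
\begin{equation}
\label{LM}
L\equiv M+2d\xi .
\end{equation}
Choose a rational number $\kappa'$ with $\kappa\leq\kappa'<\kappa+2d/\mu$. Then
$$L-\kappa'R\equiv(M-\kappa\mu\xi)+\big(2d-(\kappa'-\kappa)\mu\big)\xi .$$
By Proposition \ref{nef}, this is the sum of a nef class and an ample class. So
$L-\kappa'R$ is ample, and its height is bounded from below on $X^d(\Qbar)$. As
$h\geq0$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ff}]
The quotient $\deg j/[K:K_0]$ does not change when $K$ is replaced by $K_0(x)$,
so we may assume that $K=K_0(x)$. Conditions (A) and (B) remain true when $d$ is
decreased, so we may also assume that $d=[K:K_0]$.

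Let $B$ and $B'$ be the curves with function fields $K_0$ and $K$. Let $t$ be the
degree of $x:B'\rightarrow X$, so that $\deg j=\mu t$. The image $Z$ of $B'$ in
$B\times X$ is a possibly singular curve which is birational to $B'$.

Let $Y\rightarrow B$ be the Galois closure of $B'\rightarrow B$, and let $r$ be
its degree. The pull-back of $Z$ to $Y\times X$ is the sum of the graphs of $d$
morphisms $u_1,\ldots,u_d$, with $H=rt$. By \eqref{degM} and Proposition
\ref{nef},
$$rZ^2=\sum_{i,j}(u_i\cdot u_j)=-\deg\mathbf u^*M\leq-\kappa\mu rt .$$
So $Z^2\leq-\kappa\deg j$. The adjunction formula on $B\times X$ now gives
\begin{equation}
\label{adj}
2g_K-2\leq2p_a(Z)-2\leq-\kappa\deg j+(2\gamma-2)d+(2g-2)t .
\end{equation}
By the Riemann--Hurwitz formula, $2g_K-2\geq(2g-2)t$. Hence
$\kappa\deg j\leq(2\gamma-2)d$, which is a).

By \eqref{genus} we have $(2g-2)t\leq(\deg j)/6$. So \eqref{adj} and a) give
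$$2g_K-2\leq(2\gamma-2)d+\Big(\frac16-\kappa\Big)\deg j
\leq\frac{(2\gamma-2)d}{6\kappa},$$
which is b).
\end{proof}

\section{Sharpness and sporadic points}

We first show that neither the factor nor the range in Theorem \ref{main} can be
improved by much.

\begin{proposition}
\label{sharp}
Let $X$ be a modular curve of index $\mu$ and of positive genus.
\begin{itemize}
\item[a)] For every $d$ there is a constant $C'=C'(X,d)$ such that
$$\hat h\Big(\sum_{i=1}^d[x_i-\infty]\Big)
\leq\Big(\frac16+\frac{2d}\mu\Big)\sum_{i=1}^dh(j(x_i))+C'$$
for all distinct points $x_1,\ldots,x_d\in X(\Qbar)$.
\item[b)] If $d\geq\mu/24+2$, then \eqref{mainineq} fails for every $\kappa>0$
and every $C$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{defM} and \eqref{LM},
$$\Big(\frac16+\frac{2d}\mu\Big)R-L-2\sum_{i<j}\Delta_{ij}
\equiv\Big(\frac\mu6-(2g-2)\Big)\xi .$$
This class is ample by \eqref{genus}. The height of $\sum\Delta_{ij}$ is bounded
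from below outside its support, and a) follows.

Over $\Qbar$, the curve $X$ has a non-constant map to $\mathbb P^1$ of degree at
most $(g+3)/2\leq\mu/24+2$. Complete each of its fibres to a divisor of degree
$d$ by adding copies of $\infty$. These divisors all have the same class, while
the heights of their points are unbounded. This proves b).
\end{proof}

Suppose now that $X$ is defined over $\Q$, and let $x$ be a point whose degree
$d$ satisfies (B). The proof of Proposition \ref{sharp} b) shows that $d$ is less
than the gonality, so a non-cuspidal such point is sporadic in the sense of
\cite{naj}. Let $D$ be the sum of the conjugates of $x$. Theorem \ref{main} and
Proposition \ref{sharp} give
$$\Big(\frac1{12}-\varepsilon\Big)d\,h(j(x))-C\leq\hat h([D-d\infty])
\leq\Big(\frac16+\varepsilon\Big)d\,h(j(x))+C'.$$
To exclude sporadic points on $X_1(n)$ for all large $n$ by means of the
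left-hand inequality, one would need a good bound for $C$ in terms of $n$. Our
proof shows that a class is ample, but it does not produce sections of small
height, and we have not been able to obtain such a bound.

\end{document}
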